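\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Remarks}[Theorem]{Remarks}
\newtheorem{Hypothesis}[Theorem]{Hypothesis}
\numberwithin{equation}{section}

\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\sHom}{\underline{\operatorname{Hom}}}
\newcommand{\sEnd}{\underline{\operatorname{End}}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\CD}{\mathcal D}
\newcommand{\CH}{\mathcal H}
\newcommand{\CT}{\mathcal T}
\newcommand{\Tb}{\mathbf T}
\newcommand{\Mb}{\mathbf M}
\newcommand{\ep}{\varepsilon}

\begin{document}

\title[Twisted group algebras and the abelian defect group conjecture]
{On blocks stably equivalent to twisted group algebras and a family of cases of the abelian defect group conjecture}
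\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider a $p$-block with abelian defect group $P$, inertial quotient $E$ and K\"ulshammer--Puig class $\alpha$, and let $E_\alpha$ be the largest $\alpha$-regular subgroup of $E$. We prove the splendid form of Brou\'e's abelian defect group conjecture whenever $[P,E_\alpha]$ is cyclic. There is no restriction on $p$ or on the rank of $P$, and $E$ need not be abelian. We also show that every stable equivalence of Morita type with $k_\alpha(P\rtimes E)$ lifts to a derived equivalence as soon as $C_P(E_\alpha)\neq1$. The classification of finite simple groups is not used.
\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be an algebraically closed field of characteristic $p$, $G$ a finite group, $A$ a block of $kG$ with abelian defect group $P$, and $C$ its Brauer correspondent in $kN_G(P)$. Brou\'e \cite{Br} conjectured that $A$ and $C$ are derived equivalent, and Rickard \cite{Ri96} refined this by asking for a splendid equivalence. By \cite{Ku}, $C$ is Morita equivalent to a twisted group algebra $k_\alpha(P\rtimes E)$, where $E$ is the inertial quotient and $\alpha\in H^2(E,k^\times)$.

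Kessar \cite{Ke} proved that $A$ and $C$ are Morita equivalent if $P\cong C_3\times C_3$ and $C$ is non-nilpotent with one simple module. Blocks of rank two with one simple module were studied further in \cite{BKL} and \cite{Hu}. Using the classification of finite simple groups, Jiang, Zhang and Zhou \cite{JZZ} have now shown that $A$ is inertial whenever its simple modules form a single orbit under automorphisms of $G$; see also \cite{ZZ}. Under conditions on the hyperfocal subgroup $[P,E]$, Watanabe \cite{Wa} obtained a perfect isometry when it is cyclic, and Hu, Zhang and Zhou \cite{HZZ} proved the conjecture when it is a Klein four group. Here we show that only a part of $E$, singled out by $\alpha$, needs to be restricted.

For commuting elements $z,n\in E$, define $\langle z,n\rangle\in k^\times$ by $\hat z\hat n=\langle z,n\rangle\,\hat n\hat z$, where $\hat z,\hat n$ are the corresponding basis elements of $k_\alpha E$. Call a subgroup $N$ of $E$ \emph{$\alpha$-regular} if $\langle z,n\rangle=1$ for all $n\in N$ and $z\in C_E(N)$. For cyclic $N$ this is the usual notion of an $\alpha$-regular element. Two $\alpha$-regular subgroups generate an $\alpha$-regular subgroup, so there is a largest one. We denote it by $E_\alpha$; it is normal in $E$. If $E$ is abelian, $E_\alpha$ is the radical of the alternating form $\langle\ ,\ \rangle$.

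\begin{Theorem}\label{blocks}
Let $A$ be a block of $kG$ with abelian defect group $P$, and let $C$, $E$, $\alpha$ be as above. Suppose that $[P,E_\alpha]$ is cyclic. Then there is a splendid Rickard equivalence between $A$ and $C$. If $E_\alpha=1$, then $A$ and $C$ are Morita equivalent.
\end{Theorem}

By \cite[Theorem 5.2]{Ri96} the splendid equivalence lifts to any complete discrete valuation ring with residue field $k$. The theorem of \cite{Ke} is the case $P\cong C_3\times C_3$, $E\cong C_2\times C_2$, $E_\alpha=1$. As in that paper, the result on blocks rests on a result about abstract algebras.

\begin{Theorem}\label{algebras}
Let $E$ be a $p'$-group of automorphisms of a finite abelian $p$-group $P$, and let $\alpha\in H^2(E,k^\times)$. Suppose that $C_P(E_\alpha)\ne1$. Then every stable equivalence of Morita type between an indecomposable symmetric $k$-algebra $A$ and $k_\alpha(P\rtimes E)$ is induced by a derived equivalence. If moreover $E_\alpha=1$, then the two algebras are Morita equivalent.
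\end{Theorem}

For an arbitrary block with abelian defect group we obtain a reduction. The normalisation in its statement is explained in Section \ref{gluing}.

\begin{Theorem}\label{reduction}
Let $A$ be any block of $kG$ with abelian defect group $P$. Set $R=C_P(E_\alpha)$ and let $(R,e_R)$ be the corresponding Brauer pair. If $kN_G(R,e_R)e_R$ has a normalised splendid Rickard equivalence with its Brauer correspondent, then so does $A$.
\end{Theorem}

The proofs have three steps. First, we lift stable equivalences for algebras with a tensor factor $k[x]/(x^n)$, by lifting the images of the simple modules as in Rickard's version \cite{Ri02} of Okuyama's method. Carlson's theorem \cite{Ca} on modules over $p$-groups with stable endomorphism ring $k$ is a precursor of this step. Second, we descend from $E$ to an $\alpha$-regular subgroup, where such a tensor factor appears. This uses invariance under connected groups of automorphisms, an idea of Rouquier \cite{Ro11} which is also the key to \cite{Ke}. Third, following the inductive approach proposed in \cite{Ro01}, we correct a complex of $p$-permutation bimodules one Brauer pair at a time.

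\begin{Remarks}
(i) Let $r\ge 3$ be odd, let $E=C_2^r$ act diagonally on $P=C_3^r$, and let the radical of $\langle\ ,\ \rangle$ be generated by one of the $r$ reflections. Then Theorem \ref{blocks} applies, although $[P,E]=P$ and $C$ has two simple modules. For a non-abelian example let $E=D_8\times\langle c\rangle\times\langle s\rangle$, of order $32$, act on $C_3^2\times C_3\times C_3$. Let $\alpha$ be the non-trivial class on $D_8$ times the class pairing $c$ with a character of $D_8$ whose kernel is a Klein four group. Then $E_\alpha=\langle s\rangle$, and the theorem applies again.

(ii) We do not obtain the conjecture for all blocks with defect group of order $9$, since we cannot lift stable equivalences when $P$ is non-cyclic and $C_P(E_\alpha)=1$. Also, $E_\alpha$ can be larger than the subgroup generated by the $\alpha$-regular elements, so we do not claim to recover all of \cite{JZZ}.
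\end{Remarks}

\section{Background results on lifting stable equivalences}

Algebras and modules are finite dimensional over $k$, and $^*$ denotes the $k$-dual. For a symmetric algebra $C$, let $\CD(C)$ be the bounded derived category. The stable category is its quotient by the perfect complexes \cite{Ri89}. We write $\Hom$ and $\sHom$ for morphisms in these two categories. A \emph{lift} of an object $S$ of the stable category is an object of $\CD(C)$ stably isomorphic to $S$. For $T$ perfect we have the dualities
\begin{equation}\label{dual}
\Hom(T,Y)\cong\Hom(Y,T)^*,\qquad \sHom(Y,Y'[-1])\cong\sHom(Y',Y)^*.
\end{equation}
Comparing projective, injective and complete resolutions gives the exact sequence
\begin{equation}\label{tate}
\Hom(Y,Y')\to\sHom(Y,Y')\to\Hom(Y',Y[-1])^*.
\end{equation}
A family $(Y_i)$ in $\CD(C)$ is \emph{orthogonal} if $\dim\Hom(Y_i,Y_j)=\delta_{ij}$ and $\Hom(Y_i,Y_j[m])=0$ for all $m<0$.

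\begin{Hypothesis}\label{hyp}
$A$ and $C$ are indecomposable, non-simple symmetric algebras, and $M$ is a $(C,A)$-bimodule inducing a stable equivalence of Morita type. The indecomposable non-projective $C$-modules corresponding to the simple $A$-modules are $S_1,\dots,S_l$.
\end{Hypothesis}

We use two known results. An orthogonal family which generates $\CD(C)$ is the image of the simple modules of some algebra under a derived equivalence \cite[Theorem 5.1]{Ri02}. Under Hypothesis \ref{hyp}, if all $S_i$ are simple then the non-projective summand of $M$ induces a Morita equivalence \cite[Theorem 2.1]{Li}. The point of the next proposition is that generation is automatic.

\begin{Proposition}\label{criterion}
Assume Hypothesis \ref{hyp}, and suppose that the $S_i$ have orthogonal lifts $Y_i$. Then $M$ is stably isomorphic, as a bimodule, to a two-sided tilting complex $Z$. If a pair of automorphisms of $C$ and $A$ fixes the stable class of $M$, and the first permutes the $Y_i$, then the pair fixes $Z$ up to isomorphism.
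\end{Proposition}

\begin{proof}
Let $\CT$ be the triangulated subcategory generated by the $Y_i$, and $\CH$ their closure under extensions. By orthogonality, $\CH$ is the heart of a bounded $t$-structure on $\CT$, of finite length and with simple objects $Y_i$ (see \cite[Section 3]{RR}). The homology of the objects of $\CH$ lies in a fixed range of degrees.

By (\ref{tate}), every stable morphism $Y_i\to Y[1]$ with $Y\in\CH$ comes from $\CD(C)$. By induction on length, the image under $M$ of any $A$-module therefore has a lift in $\CH$. For the projective cover of the $i$-th simple module we obtain a lift $T_i$ with quotient $Y_i$. Then $T=\bigoplus T_i$ is stably zero, so perfect. By (\ref{dual}), $\Hom(T,Y[m])=0=\Hom(Y,T[m])$ for $Y\in\CH$ and $m\ne0$, and $T$ is both a projective generator and an injective cogenerator of $\CH$. Dimension shifting along resolutions in $\CH$ gives, for $X\in\CD(C)$:

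(a) if $\Hom(T,X[m])=0$ for all $m<0$, then $\Hom(\CH,X[m])=0$ for all $m<0$;

(b) if $\Hom(T,X[m])=0$ for all $m$, then $\Hom(\CT,X)=0=\Hom(X,\CT)$.

Let $d(X)=\sum_m\dim\Hom(T,X[m])$. If $d(X)\ne0$, shift $X$ so that the first non-zero term has $m=0$. By (a), $\Hom(-,X)$ is left exact on $\CH$. It is non-zero, so there is a non-zero map $Y_i\to X$. The induced map on $\Hom(T,-)$ is non-zero, and is injective because $\Hom(T,Y_i)$ is a simple $\End(T)$-module. Hence the cone has smaller $d$. By induction and (b), $\CD(C)$ is the product of $\CT$ and the subcategory where $d=0$. As $C$ is indecomposable, $\CT=\CD(C)$.

There are now a symmetric algebra $C'$ and a two-sided tilting complex $Z'$ of $(C,C')$-bimodules taking the simple modules to the $Y_i$. The stable equivalence given by $Z'^*\otimes_CM$ preserves simple modules, so it is given by a Morita bimodule $M'$. Set $Z=Z'\otimes_{C'}M'$. If $Z_1$ is the twist of $Z$ by a pair of automorphisms as in the statement, then $Z^*\otimes_CZ_1$ permutes the simple $A$-modules. So it is an invertible bimodule. It is stably isomorphic to $A$, hence isomorphic to $A$.
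\end{proof}

\begin{Lemma}\label{serial}
Assume Hypothesis \ref{hyp} with $C$ a Nakayama algebra. Then the $S_i$ have orthogonal lifts which are permuted by every automorphism of $C$ permuting the $S_i$.
\end{Lemma}

\begin{proof}
Let $n$ be the length of the indecomposable projective modules, and call an indecomposable module short if its length is at most $n/2$. No non-zero map between short modules factors through a projective. Put $Y_i=S_i$ if $S_i$ is short. Otherwise $\Omega S_i$ is short, and we put $Y_i=(\Omega S_i)[1]$. The conditions on $(Y_i,Y_j)$ are clear unless $S_i$ is short and $S_j$ is not. In that case $\Hom(Y_i,Y_j)=\sHom(S_i,S_j)=0$ and $\Hom(Y_i,Y_j[-1])=\sHom(S_j,S_i)^*=0$.
\end{proof}

\begin{Lemma}\label{clifford}
Let $C$ be a crossed product of a finite $p'$-group with $C'$, both algebras being symmetric. Let $Y\in\CD(C')$ be isomorphic to all its conjugates.

(i) $\End(\Ind Y)$ is semisimple if and only if $\End(Y)$ is, and likewise for $\sEnd$.

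(ii) If $\End(Y)\to\sEnd(Y)$ induces an isomorphism modulo radicals, then the same holds for $\Ind Y$. In particular, every stable summand of $\Ind Y$ then lifts to a summand of $\Ind Y$.
\end{Lemma}

\begin{proof}
In either category, the endomorphism algebra of $\Ind Y$ is a crossed product of the $p'$-group with that of $Y$. Its radical is therefore generated by the radical of the identity component.
\end{proof}

\section{The case of a tensor factor $k[x]/(x^n)$}

\begin{Proposition}\label{tensor}
Let $\Lambda$ be a symmetric algebra with no simple block, let $n\ge2$, and grade $C=\Lambda\otimes k[x]/(x^n)$ by the degree in $x$. Let $S_1,\dots,S_l$ be indecomposable gradable $C$-modules with $\dim\sHom_C(S_i,S_j)=\delta_{ij}$. Then the $S_i$ have orthogonal lifts, and these are unique up to isomorphism.
\end{Proposition}

\begin{proof}
\emph{Step 1.} View $Y,Y'\in\CD(\Lambda)$ as complexes of graded $C$-modules concentrated in internal degree $0$. The K\"unneth formula gives
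\begin{equation}\label{kunneth}
\Hom_C(Y,Y')=\bigoplus_{s\ge0}\Hom_\Lambda(Y,Y'[-s]).
\end{equation}
The term $s=0$ consists of the morphisms of degree $0$. The other terms consist of graded morphisms to shifts of $Y'$ lying in positive internal degrees.

A graded module concentrated in degree $0$ has no non-zero graded map to a projective module generated in degrees $\ge0$, because $x$ is injective on the degree $0$ part of the latter. So if the target is moved to a degree $\geq 0$, graded $\mathrm{Ext}^m$ between $\Lambda$-modules agrees with graded Tate $\mathrm{Ext}^m$ for all $m\in\mathbb Z$. The five lemma extends this to complexes. Thus $\CD(\Lambda)$ embeds fully faithfully in the graded stable category of $C$, and (\ref{kunneth}) embeds in $\sHom_C(Y,Y')$.

\emph{Step 2.} For $Z\in\CD(C)$ let $K$ be the cone of the endomorphism $x\otimes1-1\otimes x$ of $C\otimes_\Lambda Z$. There is a triangle $Z[1]\to K\to Z\to Z[2]$. Suppose that $x$ acts as zero on $Z$ in $\CD(C)$. Then $x\otimes1-1\otimes x$ induces zero on $\Hom_C(C\otimes_\Lambda Z,Z[m])=\Hom_\Lambda(Z,Z[m])$. Computing $\Hom_C(K,Z[m])$ from the two triangles gives
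\begin{equation}\label{ineq}
\sum_{j=m-1}^m\dim\Hom_\Lambda(Z,Z[j])\le\sum_{j=m-1}^m\dim\Hom_C(Z,Z[j]).
\end{equation}
The same holds for $\sHom$ if $x$ acts as zero on $Z$ in the stable category.

\emph{Step 3.} Let $S=\bigoplus_jS^j$ be one of the $S_i$. Since $\sEnd_C(S)=k$, multiplication by $x$ is stably zero. By (\ref{dual}) and the stable form of (\ref{ineq}) with $m=0$, we get $2\dim\sEnd_\Lambda(S)\le2$. So at most one of the $\Lambda$-modules $S^j$ is non-projective.

The identity of a projective $C$-module has the form $\sum_{i=0}^{n-1}x^i\varphi_0x^{n-1-i}$ with $\varphi_0$ a $\Lambda$-linear map. Hence on $S$ we have
$$x=\sum_{i=0}^{n-1}x^i\varphi x^{n-1-i},$$
where $\varphi$ factors through a projective $\Lambda$-module and may be taken homogeneous of degree $2-n$. Put $\pi_i=x^{i-1}\varphi x^{n-1-i}$ for $1\le i\le n-1$, and $\pi_0=1-\sum_{i=1}^{n-1}\pi_i$. Then $x\pi_i=\pi_{i+1}x$ for all $i\in\mathbb Z/n$. This is immediate for $1\le i\le n-2$, and the displayed formula gives
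$$x\pi_0=\varphi x^{n-1}=\pi_1x,\qquad x\pi_{n-1}=x^{n-1}\varphi=\pi_0x.$$
For $a\in\mathbb Z/n$ let $\theta_a$ act on $S^j$ as $\pi_{j-a}$. The $\theta_a$ are $C$-endomorphisms with sum $1$, so one of them is invertible. After shifting the grading, we may assume that $\theta_0$ is invertible and that $S^{mn}$ is projective for all $m\ne0$.

For $1\le i\le n-1$, $\pi_i$ is now an automorphism of $S^{mn+i}$. So $S^{mn+i}$ is projective and $x^{i-1}\colon S^{mn+1}\to S^{mn+i}$ is surjective. This map is also injective, because $\pi_1=\varphi x^{n-2}$ is. Thus $S$ is filtered by the graded modules $S^{mn}$ and $S^{mn+1}\otimes k[x]/(x^{n-1})$. These are the Heller translates $\Omega^{2m}$ and $\Omega^{2m+1}$ of the $\Lambda$-modules $S^{mn}$ and $S^{mn+1}$ placed in degree $0$. By Step 1 the image of $\CD(\Lambda)$ is a triangulated subcategory, so it contains $S$.

Choose lifts $Y_i\in\CD(\Lambda)$ of the $S_i$. Since (\ref{kunneth}) embeds in the stable morphisms, the $Y_i$ are orthogonal in $\CD(\Lambda)$. By (\ref{kunneth}) again, they are orthogonal in $\CD(C)$.

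\emph{Step 4.} No $Y_i$ is perfect over $\Lambda$. Otherwise (\ref{dual}) shows that $\Hom_\Lambda(Y_i,Y_i[m])=0$ for all $m\ne0$, and that the left and right orthogonals of $Y_i$ coincide. Then $Y_i$ generates a direct factor $\CD(k)$ of $\CD(\Lambda)$, contrary to the hypothesis on $\Lambda$.

Let $(Z_i)$ be any orthogonal lifts. Then $x$ acts as zero on $Z_i$ in $\CD(C)$, and (\ref{ineq}) gives $\Hom_\Lambda(Z_i,Z_i[m])=0$ for $m<0$. For a complex without negative self-extensions, an action of an algebra in the derived category comes from a bimodule complex which is unique up to isomorphism \cite{Kel}. So we may take $Z_i\in\CD(\Lambda)$, with $x$ acting as zero. A stable isomorphism $Y_i\cong Z_i$ spans $\sHom_C(Y_i,Z_i)$, so it is homogeneous. Its degree is $0$, as one sees by restricting to $\Lambda$, where $Y_i$ is stably non-zero. By Step 1, $Y_i\cong Z_i$.
\end{proof}

\section{Twisted group algebras and their automorphism groups}

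In this section $L$ is a finite $p'$-group acting on an abelian $p$-group $P\ne1$, $F$ is a normal subgroup of $L$ acting faithfully, and $\alpha\in H^2(L,k^\times)$. For $N\le F$ put $B_N=k_\alpha(P\rtimes N)$. We assume Hypothesis \ref{hyp} with $C=B_F$, and that conjugation by $L$ permutes the $S_i$. Put $S=\bigoplus S_i$.

Call a normal subgroup $N$ of $L$ contained in $F$ \emph{good} if $\Ind_N^F\Res_NS$ is stably a direct sum of copies of the $S_i$. Thus $F$ is good. For good $N$, let $S'_1,S'_2,\dots$ be the distinct non-projective indecomposable summands of $\Res_NS$. They are permuted by $L$.

\begin{Lemma}\label{connected}
Let $N$ be good. Then $\dim\sHom(S'_a,S'_b)=\delta_{ab}$, and every connected algebraic group of automorphisms of $B_N$ fixes each $S'_a$ up to isomorphism.
\end{Lemma}

\begin{proof}
The first assertion follows from Lemma \ref{clifford}(i). For a $B_N$-module $X$, let $\Theta X$ be the non-projective part of the $A$-module $M^*\otimes_C\Ind X$. Each $\Theta S'_b$ is semisimple. If $X$ is not projective then $\Theta X$ has a simple quotient, so by adjunction there is a stably non-zero map $f\colon X\to S'_b$ for some $b$.

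Any such $f$ induces a surjection $\Theta X\to\Theta S'_b$. Otherwise some stably non-zero map $\Ind S'_b\to S$ would kill $\Ind f$. Its adjoint $S'_b\to\Res_NS$ is stably a split monomorphism, so $f$ would be stably zero.

Now let $X$ be the twist of $S'_a$ by an element $\gamma$ of the connected group. The dimension of $\sHom(X,S'_b)$ is upper semicontinuous in $\gamma$. So is the dimension of $\Theta X$, because the multiplicity of an indecomposable projective summand of an $A$-module is the rank of a socle element of $A$ on that module. For $\gamma$ in an open neighbourhood of $1$ we therefore have $b=a$ above, and the surjection $\Theta X\to\Theta S'_a$ is bijective. Then $\Ind f$, and hence $f$, is a stable isomorphism. The stabiliser of $S'_a$ thus contains a non-empty open set, so it is the whole group.
\end{proof}

\begin{Lemma}\label{descent}
If $N$ is good, then so is
$$N'=\{n\in N:\langle z,n\rangle=1\text{ for all }z\in C_L(N)\}.$$
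\end{Lemma}

\begin{proof}
Clearly $N'$ is normal in $L$. Write $P$ as a product of $L$-stable homocyclic groups $P_j$ of exponent $n_j$, and choose $L$-stable complements $V_j$ to $J(kP_j)^2$ in $J(kP_j)$. Then $kP_j$ is the quotient of the symmetric algebra of $V_j$ by the $n_j$-th powers of the elements of $V_j$. So the connected group $\prod_j\GL_{kN}(V_j)$ acts on $B_N$, fixing $k_\alpha N$ pointwise.

For $z\in C_L(N)$ this group contains the element $\gamma_z$ which acts as $z$ on $kP$. Conjugation by $\hat z$ is the product of $\gamma_z$ and the twist by the linear character $\chi_z=\langle z,-\rangle$ of $N$. By Lemma \ref{connected}, twisting by $\chi_z$ therefore permutes the $S'_a$. The $\chi_z$ form the full character group of $N/N'$. Hence $\Ind_{N'}^N\Res_{N'}S'_a$, which is the sum of these twists of $S'_a$, is a sum of modules $S'_b$. Inducing to $F$ gives the result.
\end{proof}

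\begin{Proposition}\label{twisted}
Suppose that $P$ is cyclic, or that $C_P(N)\ne1$ for every $\alpha$-regular subgroup $N$ of $L$ contained in $F$. Then the $S_i$ have orthogonal lifts which are permuted by $L$.
\end{Proposition}

\begin{proof}
If $P$ is cyclic, apply Lemma \ref{serial}. Otherwise let $N$ be a minimal good subgroup. It is $\alpha$-regular in $L$ by Lemma \ref{descent}. Since $P=[P,N]\times C_P(N)$, we can write $P=P_1\times\langle g\rangle$ with $1\ne g\in C_P(N)$ and with $P_1\ne1$ stable under $N$. So
$$B_N=k_\alpha(P_1\rtimes N)\otimes k[x]/(x^n),\qquad x=g-1,$$
and the first factor has no simple block.

By Lemma \ref{connected}, $S'_a$ is fixed by the automorphisms $x\mapsto\lambda x$. The pairs consisting of $\lambda\in k^\times$ and an isomorphism of $S'_a$ with its twist form an algebraic group mapping onto $k^\times$. Choose a one-parameter subgroup which maps onto $k^\times$. Since $S'_a$ is indecomposable, its weights give, after a shift and a rescaling, a grading of $S'_a$.

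By Proposition \ref{tensor} the $S'_a$ have orthogonal lifts $Y'_a$, and by uniqueness $L$ permutes them. Put $Y'=\bigoplus Y'_a$. The restriction of $\Ind_N^FY'$ is a sum of copies of $Y'$, so $\Ind_N^FY'$ has no negative self-extensions. By Lemma \ref{clifford} its endomorphism algebra is semisimple and maps isomorphically onto its stable endomorphism algebra. Its indecomposable stable summands are exactly the $S_i$, because $N$ is good and has index prime to $p$. So its distinct indecomposable summands are the required lifts.
\end{proof}

\section{Modifying complexes of $p$-permutation modules}

Let $\Gamma$ be a finite group and $X$ a bounded complex of $p$-permutation $k\Gamma$-modules. We write $X(D)$ for the Brauer construction at a $p$-subgroup $D$. The following is due to Bouc \cite{Bo}.

\begin{Lemma}\label{bouc}
If $X(D)$ is acyclic for all $D\ne1$, then $X$ is homotopy equivalent to a bounded complex of projective modules.
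\end{Lemma}

\begin{proof}
Remove all contractible summands. If $X\ne0$, let $D$ be a vertex of largest order of a summand of a term. Then $X(D)$ is a non-zero bounded complex of projective $kN_\Gamma(D)/D$-modules with radical differentials. It is not acyclic, so $D=1$.
\end{proof}

Let $(D,\ep)$ be a Brauer pair with $D$ abelian. A \emph{modification} of $X$ at $(D,\ep)$ is a bounded complex $X'$ with the following two properties. Its terms are those of $X$ plus relatively $D$-projective $p$-permutation modules. Further, $\ep'X'(D')\cong\ep'X(D')$ unless $(D',\ep')$ is conjugate to $(D,\ep)$ or $D'$ is conjugate to a proper subgroup of $D$.

Put $N=N_\Gamma(D,\ep)$ and $Y=\ep X(D)$. Let $W$ be a normal $p$-subgroup of $N/D$ which lies in the centre of $C_\Gamma(D)/D$, and suppose that the terms of $Y$ are free over $kW$. Put $J=J(kW)$, $\bar N=(N/D)/W$ and $\bar X=Y/JY$. Let $\bar N_0$ be the image of $C_\Gamma(D)$ in $\bar N$. We only consider complexes $Z$ and $\bar K$ on which $\ep$ acts as the identity.

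\begin{Lemma}\label{cone}
Let $\bar K\to\bar X\to Z\to\bar K[1]$ be a triangle in $\CD(k\bar N)$ with $\bar K$ perfect. Suppose that $\Hom(\bar K,V\otimes Z[m])=0$ for all $m\ge1$ and all $k[\bar N/\bar N_0]$-modules $V$. Then there is a modification $X'$ of $X$ at $(D,\ep)$ with $\bar X'\cong Z$.
\end{Lemma}

\begin{proof}
Let $\Tb$ be the free algebra on the $\Gamma$-set $\coprod_{D'<D}\Gamma/D'$, with generators in degree $-1$. Give it the differential $d_\Tb$ sending each generator to $1$. For $D'<D$ the unit is a boundary in $\Tb^{D'}$, so $\Tb^{D'}$ is acyclic. Put $V_j=H^{-j}(\Tb^D)$; thus $V_0=k$. For a permutation $kD$-module $B$, multiplication induces a natural isomorphism
\begin{equation}\label{fixed}
V_j\otimes B(D)\cong H^{-j}((\Tb\otimes B)^D),
\end{equation}
as one checks on $B=k[D/D']$ for $D'\le D$.

The group $C_\Gamma(D)$ acts trivially on $V_j$. Indeed, for $g\in C_\Gamma(D)$ the map $g-1$ is a $kD$-endomorphism of $\Tb$ which vanishes in degree $0$. The complexes $\Hom_D(\Tb^{-j},\Tb)$ are acyclic for $j\ge1$, so $g-1$ is null-homotopic.

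Represent $\bar K\to\bar X$ by a chain map from a bounded complex of projectives. Let $K$ be a graded projective $k[N/D]$-module with $K/JK=\bar K[1]$ as graded modules, and give $K$ the zero differential. Let $\partial$ be the total differential of $\Tb\otimes(X\oplus K)$, and put
$$\Mb=(\Tb\otimes(X\oplus K))^D,\qquad\mathfrak g=\Hom^\bullet_{kN}(K,\Mb).$$
We identify $\mathfrak g$ with the dg algebra of $\Tb$-linear $kN$-endomorphisms of $\Tb\otimes(X\oplus K)$ which vanish on $X$. We look for $\delta\in\mathfrak g^1$ with $\partial(\delta)+\delta^2=0$ which induces on $\bar X\oplus\bar K[1]$ the differential of the mapping cone.

Let $\Mb_j$ (respectively $\Mb_j^+$) consist of the components of $\Mb$ of $\Tb$-degree less than $-j$, together with the $d_\Tb$-cycles (respectively boundaries) of $\Tb$-degree $-j$. So
$$\Mb=\Mb_0\supseteq\Mb_0^+\supseteq\Mb_1\supseteq\Mb_1^+\supseteq\cdots.$$
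By (\ref{fixed}), $\ep(\Mb_j/\Mb_j^+)=V_j\otimes(Y\oplus K)$. Refine this layer by the submodules $V_j\otimes J^i(Y\oplus K)$. Applying the exact functor $\Hom^\bullet_{kN}(K,-)$ yields a descending chain of dg ideals of $\mathfrak g$, which reaches zero in each degree. All layers $I/I'$ other than the first have square zero. For $\Mb_0^+/\Mb_1$ this uses that every element of $\Tb^D$ of degree $-1$ is a cycle.

The mapping cone solves our equation in the first layer. If $\delta$ solves it modulo $I$, then $\partial(\delta)+\delta^2$ is a $2$-cocycle of $I/I'$ for the differential $\partial+[\delta,-]$. If it is a coboundary, then $\delta$ can be corrected by an element of $I$ to a solution modulo $I'$. There are two kinds of layer.

For a layer coming from $\Mb_j^+/\Mb_{j+1}$, filter by the degree in $X\oplus K$ minus the degree in the source $K$. This filtration is finite, and only $d_\Tb$ survives in the associated graded complex. So the layer is acyclic.

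Any other layer is the complex $\Hom^\bullet_{k\bar N}(\bar K[1],V\otimes Z)[j]$, where $Z$ is represented by the mapping cone and $V=V_j\otimes J^i/J^{i+1}$. The group $\bar N_0$ acts trivially on $V$. So the second cohomology group is $\Hom(\bar K,V\otimes Z[j+1])=0$. Hence $\delta$ exists.

Extend $\delta$ to a $\Tb$-linear, $\Gamma$-equivariant map, making $\Tb\otimes(X\oplus\Ind_N^\Gamma K)$ a complex. All summands of negative $\Tb$-degree are projective relative to proper subgroups of $D$. Let $X'$ be a brutal truncation containing $X\oplus\Ind_N^\Gamma K$. Since $(\Ind_N^\Gamma K)(D)=\Ind_N^{N_\Gamma(D)}K$, this is a modification of $X$, and $\bar X'$ is the mapping cone.
\end{proof}

\begin{Proposition}\label{modify}
Suppose that $|\bar N:\bar N_0|$ is prime to $p$. Let $Z\in\CD(k\bar N)$ be stably isomorphic to $\bar X$, with $\Hom_{\bar N_0}(Z,Z[m])=0$ for $m<0$. Then there is a modification $X'$ of $X$ at $(D,\ep)$ with $\bar X'\cong Z$.
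\end{Proposition}

\begin{proof}
Fix a large integer $n$. Apply Lemma \ref{cone} to $X^*$, taking for $\bar K$ the part in degrees $>-n$ of a minimal projective resolution of $\bar X^*$. The cone is a module placed in degree $-n$, so the vanishing condition holds for degree reasons. Dualising back, we may assume that $\bar X\cong B[-n]$, where $B$ is a module without projective summands.

Then $B$ is also the module of $n$-cocycles of a minimal injective resolution of $Z$. Let $I$ be the part of that resolution in degrees $<n$. We have a triangle $I[-1]\to B[-n]\to Z\to I$. Over $\bar N_0$ and for $m\ge1$, the space $\Hom(I[-1],Z[m])$ is dual to $\Hom(Z,I[-m-1])$. The latter lies in an exact sequence between $\Hom(Z,Z[-m-1])=0$ and $\Hom(Z,B[-n-m])=0$. Restriction to $\bar N_0$ is faithful, so Lemma \ref{cone} applies with $\bar K=I[-1]$.
\end{proof}

\section{From local to global equivalences}\label{gluing}

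Let $A=kGb$ have abelian defect group $P$. Fix a maximal $b$-Brauer pair $(P,e_P)$, with subpairs $(U,e_U)$ for $U\le P$. The group $H=N_G(P,e_P)$ controls the fusion of these subpairs, and $E=H/C_G(P)$. By \cite{Ku} there is an isomorphism
\begin{equation}\label{normal}
kHe_P\cong\mathrm{Mat}_d(k)\otimes k_\alpha(P\rtimes E)
\end{equation}
compatible with the images of $P$ and with the $E$-gradings.

View $(kH,kG)$-bimodules as modules for $\Gamma=H\times G$. Put $\ep_U=e_P\otimes e_U^\circ$, where $^\circ$ is induced by inversion in $G$. This is a block of $C_\Gamma(\Delta U)=C_H(U)\times C_G(U)$. A Brauer pair of $\Gamma$ is \emph{standard} if it is conjugate to some $(\Delta U,\ep_U)$. Subpairs of standard pairs are standard. The \emph{order} of a pair $(D,\ep)$ is $|D|$.

From now on $X$ is a bounded complex of relatively $\Delta P$-projective $p$-permutation $k\Gamma$-modules, and $X_U=\ep_UX(\Delta U)$. Consider the unit maps
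\begin{equation}\label{units}
kC_H(U)e_P\to\End^\bullet_{kC_G(U)}(X_U),\qquad (kC_G(U)e_U)^{\mathrm{op}}\to\End^\bullet_{kC_H(U)}(X_U).
\end{equation}
We say that $X$ is \emph{correct} at $(\Delta U,\ep_U)$ and its conjugates if both maps are quasi-isomorphisms. It is \emph{correct} at a non-standard pair $(D,\ep)$ if $\ep X(D)$ is acyclic.

The complex $X_1=e_PXb$ is a splendid Rickard complex if the maps (\ref{units}) for $U=1$ are homotopy equivalences of complexes of bimodules. We call it \emph{normalised} if it is correct at all non-standard pairs. Induction from $H$ to $N_G(P)$ is a Morita equivalence between $kHe_P$ and the Brauer correspondent of $A$, and it preserves splendid complexes. So we work with $H$ throughout.

\begin{Lemma}\label{local}
Let $U\le P$, and let $X$ be correct at all non-standard pairs of order greater than $|U|$. Take the cone of one of the maps (\ref{units}). Up to conjugacy and acyclic complexes, the block components of its Brauer constructions at $p$-subgroups properly containing $\Delta U$ are the corresponding cones for the $X_V$ with $U<V\le P$.
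\end{Lemma}

\begin{proof}
We treat the first map; the second is similar. Compare \cite[Section 4]{Ri96} and \cite{BP}. Only subgroups of the form $D=\{(\psi_1(v),\psi_2(v)):v\in V\}$ contribute, where $V$ is a $p$-group properly containing $U$ and the $\psi_i\colon V\to C_H(U)$ are injections extending the identity of $U$. For a similar injection $\phi\colon V\to C_G(U)$, write $X_U(\psi,\phi)$ for the Brauer construction at $\{(\psi(v),\phi(v))\}$. The natural map
$$\End^\bullet_{kC_G(U)}(X_U)(D)\to\bigoplus_\phi\Hom^\bullet_{kC_G(\phi V)}\bigl(X_U(\psi_2,\phi),X_U(\psi_1,\phi)\bigr),$$
with $\phi$ taken up to $C_G(U)$-conjugacy, is an isomorphism. It suffices to check this for homomorphisms between two permutation bimodules which are free on each side. There a basis is given by the $C_G(U)$-orbits of pairs $(\omega_1,\omega_2)$ of basis elements. Such an orbit is fixed by $D$ exactly when $\psi_i(v)\omega_i=\omega_i\phi(v)$ for a common $\phi$.

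Decompose the right hand side by blocks of the centralisers. A non-standard component of $X_U(\psi,\phi)$ is acyclic, with terms projective on each side, so it contributes an acyclic complex. Since $H$ controls fusion, a standard pair of $C_\Gamma(\Delta U)$ containing $(\Delta U,\ep_U)$ is conjugate in $C_\Gamma(\Delta U)$ to some $(\Delta V,\ep_V)$ with $U\le V\le P$. For the same reason, the injection and block on either side determine those on the other side up to conjugacy in the centraliser of $U$. So only the conjugates of $(\Delta V,e_P\otimes e_P^\circ)$ can have a non-acyclic contribution, namely $\End^\bullet_{kC_G(V)}(X_V)$. These are also the pairs at which $kC_H(U)e_P$ has a non-zero component, namely $kC_H(V)e_P$. The displayed map takes the unit to the unit, and the result follows.
\end{proof}

\begin{Proposition}\label{step}
Let $U\le P$, let $(\Delta U,\ep)$ be a Brauer pair, and let $X$ be correct at all pairs of order greater than $|U|$. Suppose that either

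(i) $(\Delta U,\ep)$ is non-standard, or

(ii) $\ep=\ep_U$, $U<P$, and $P/U$ is cyclic or $C_P(E_\alpha)\not\le U$.

\noindent Then some modification of $X$ at $(\Delta U,\ep)$ is correct at this pair.
\end{Proposition}

\begin{proof}
(i) All pairs containing $(\Delta U,\ep)$ are non-standard. By Lemma \ref{bouc}, $\ep X(\Delta U)$ is perfect over $N_\Gamma(\Delta U,\ep)/\Delta U$. Apply Lemma \ref{cone} with $W=1$ and $Z=0$.

(ii) We use the notation of Section 5 with $D=\Delta U$ and $W=(U\times U)/\Delta U$. Here $N=C_\Gamma(\Delta U)\,\Delta N_H(U)$, so $\bar N_0=C_H(U)/U\times C_G(U)/U$ has index prime to $p$ in $\bar N$. Let $\bar C$ and $\bar A$ be the block algebras of these two factors defined by $e_P$ and $e_U$. They are not simple, as $U<P$.

By Lemmas \ref{local} and \ref{bouc}, the cones of the maps (\ref{units}) are homotopy equivalent to bounded complexes of projective modules for the respective groups modulo $\Delta U$. Reduce modulo $J(kU)$. We find that over $\bar N_0$ the complex $\bar X$ is stably isomorphic to a bimodule inducing a stable equivalence of Morita type between $\bar A$ and $\bar C$.

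Put $F=C_E(U)$ and $L=N_E(U)$. Then $F$ acts faithfully on $P/U$. By (\ref{normal}), $\bar C$ is a matrix algebra over $k_\alpha((P/U)\rtimes F)$, and up to inner automorphisms $N_H(U)$ acts on it through conjugation by $L$. As $\bar X$ is a complex of $k\bar N$-modules, $L$ permutes the images of the simple $\bar A$-modules.

We check the hypothesis of Proposition \ref{twisted}. Let $F'\le F$ be $\alpha$-regular in $L$, with $C_{P/U}(F')=1$. Then $U=C_P(F')$, so $C_E(F')$ normalises $U$ and lies in $L$. Hence $F'$ is $\alpha$-regular in $E$, and $C_P(E_\alpha)\le C_P(F')=U$. By assumption $P/U$ is then cyclic, as required.

Propositions \ref{twisted} and \ref{criterion} now give a two-sided tilting complex $Z_0\in\CD(k\bar N_0)$ which lifts $\bar X$ and is isomorphic to its $\bar N$-conjugates. Both $\End(Z_0)$ and $\sEnd(Z_0)$ are local, and $\bar X$ is a stable summand of $\Ind_{\bar N_0}^{\bar N}Z_0$. By Lemma \ref{clifford}(ii), $\bar X$ lifts to a summand $Z$ of this induced complex. The restriction of $Z$ is a sum of copies of $Z_0$. It is stably isomorphic to $Z_0$, so it is $Z_0$. A two-sided tilting complex has no negative self-extensions, so Proposition \ref{modify} gives a modification $X'$ with $\bar X'\cong Z$.

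The cones of (\ref{units}) for $X'$ are bounded complexes of free $kU$-modules which become acyclic modulo $J(kU)$. Hence they are acyclic.
\end{proof}

\section{Proof of Theorems \ref{algebras}, \ref{blocks} and \ref{reduction}}

\begin{proof}[Proof of Theorem \ref{algebras}]
Every $\alpha$-regular subgroup of $E$ lies in $E_\alpha$, so it has non-trivial fixed points on $P$. The first assertion follows from Proposition \ref{twisted} with $L=F=E$ and Proposition \ref{criterion}. If $E_\alpha=1$, then $1$ is the only $\alpha$-regular element of $E$, so $k_\alpha(P\rtimes E)$ has one simple module. An algebra derived equivalent to a local algebra is Morita equivalent to it \cite{RZ}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{blocks}]
Start with $X=e_PkG$, which is induced from the bimodule $kHe_P$. It is a relatively $\Delta P$-projective $p$-permutation module, and $X(\Delta P)=kC_G(P)e_P$. So $X$ is correct at all pairs of order at least $|P|$.

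We have $P=[P,E_\alpha]\times C_P(E_\alpha)$ with cyclic first factor. Hence for every $U<P$, either $P/U$ is cyclic or $C_P(E_\alpha)\not\le U$. Apply Proposition \ref{step} to each conjugacy class of pairs $(\Delta U,\ep)$ with $U<P$, in order of decreasing $|U|$. A modification does not disturb the classes already treated. At subgroups not conjugate into $\Delta P$, the Brauer construction remains zero. We end with a complex $X$ which is correct at all pairs.

By Lemmas \ref{local} and \ref{bouc}, the cones of (\ref{units}) for $U=1$ are homotopy equivalent to bounded complexes of projective modules. They are acyclic, so they are contractible. Thus $e_PXb$ is a normalised splendid Rickard complex. If $E_\alpha=1$, the Morita equivalence follows as in the previous proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{reduction}]
Put $G'=N_G(R,e_R)$. Since $R$ is normal in $H$, we have $H\le G'$, and $(P,e_P)$ is a maximal Brauer pair of $kG'e_R$. Let $X'$ be a normalised splendid Rickard complex for $kHe_P$ and $kG'e_R$. By Lemma \ref{local} with $U=1$, it is correct at all pairs of $H\times G'$. Put $X=\Ind_{H\times G'}^{H\times G}X'$.

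Let $R\le U\le P$. By the Mackey formula, $X(\Delta U)$ is a sum of Brauer constructions of $X'$ at the subgroups $\{(u,g^{-1}ug):u\in U\}$, where $gG'$ runs over the cosets fixed by $U$. If such a summand is not acyclic, then the subgroup belongs to a standard pair of $H\times G'$, so $u\mapsto g^{-1}ug$ is induced by an element of $G'$. Since $C_G(U)\le G'$, this forces $g\in G'$. Thus $X(\Delta U)$ is the sum of $X'(\Delta U)$ and an acyclic complex, and $X$ is correct at all pairs $(\Delta U,\ep)$ with $R\le U$.

Now apply Proposition \ref{step} to the classes of pairs $(\Delta U,\ep)$ with $R\not\le U$, in order of decreasing $|U|$. Because $R$ is normal in $H$, these modifications do not disturb the pairs of the previous paragraph. The resulting complex is correct at all pairs, and we conclude as in the proof of Theorem \ref{blocks}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BKL} D. J. Benson, R. Kessar, M. Linckelmann, \emph{On blocks of defect two and one simple module, and Lie algebra structure of $HH^1$}, arXiv:1604.04437.

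\bibitem{BP} R. Boltje, P. Perepelitsky, \emph{$p$-permutation equivalences between blocks of group algebras}, arXiv:2007.09253.

\bibitem{Bo} S. Bouc, \emph{R\'esolutions de foncteurs de Mackey}, Proc. Sympos. Pure Math. \textbf{63} (1998), 31--83.

\bibitem{Br} M. Brou\'e, \emph{Isom\'etries parfaites, types de blocs, cat\'egories d\'eriv\'ees}, Ast\'erisque \textbf{181--182} (1990), 61--92.

\bibitem{Ca} J. F. Carlson, \emph{A characterization of endotrivial modules over $p$-groups}, Manuscripta Math. \textbf{97} (1998), 303--307.

\bibitem{Hu} X. Hu, \emph{Blocks with abelian defect groups of rank 2 and one simple module}, arXiv:1909.08788.

\bibitem{HZZ} X. Hu, K. Zhang, Y. Zhou, \emph{Hyperfocal subalgebras of hyperfocal abelian Frobenius blocks}, arXiv:2602.20613.

\bibitem{JZZ} F. Jiang, K. Zhang, Y. Zhou, \emph{Blocks with a single automorphism orbit of irreducible Brauer characters}, arXiv:2604.09161.

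\bibitem{Kel} B. Keller, \emph{Bimodule complexes via strong homotopy actions}, Algebr. Represent. Theory \textbf{3} (2000), 357--376.

\bibitem{Ke} R. Kessar, \emph{On blocks stably equivalent to a quantum complete intersection of dimension $9$ in characteristic $3$ and a case of the abelian defect group conjecture}, arXiv:1012.0534.

\bibitem{Ku} B. K\"ulshammer, \emph{Crossed products and blocks with normal defect groups}, Comm. Algebra \textbf{13} (1985), 147--168.

\bibitem{Li} M. Linckelmann, \emph{Stable equivalences of Morita type for self-injective algebras and $p$-groups}, Math. Z. \textbf{223} (1996), 87--100.

\bibitem{Ri89} J. Rickard, \emph{Derived categories and stable equivalence}, J. Pure Appl. Algebra \textbf{61} (1989), 303--317.

\bibitem{Ri96} J. Rickard, \emph{Splendid equivalences: derived categories and permutation modules}, Proc. London Math. Soc. (3) \textbf{72} (1996), 331--358.

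\bibitem{Ri02} J. Rickard, \emph{Equivalences of derived categories for symmetric algebras}, J. Algebra \textbf{257} (2002), 460--481.

\bibitem{RR} J. Rickard, R. Rouquier, \emph{Stable categories and reconstruction}, J. Algebra \textbf{475} (2017), 287--307.

\bibitem{Ro01} R. Rouquier, \emph{Block theory via stable and Rickard equivalences}, in: Modular representation theory of finite groups (Charlottesville, VA, 1998), de Gruyter, Berlin (2001), 101--146.

\bibitem{Ro11} R. Rouquier, \emph{Automorphismes, graduations et cat\'egories triangul\'ees}, arXiv:1008.1971.

\bibitem{RZ} R. Rouquier, A. Zimmermann, \emph{Picard groups for derived module categories}, Proc. London Math. Soc. (3) \textbf{87} (2003), 197--225.

\bibitem{Wa} A. Watanabe, \emph{On perfect isometries for blocks with abelian defect groups and cyclic hyperfocal subgroups}, Kumamoto J. Math. \textbf{18} (2005), 85--92.

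\bibitem{ZZ} K. Zhang, Y. Zhou, \emph{Blocks with one simple module and solvable groups}, arXiv:2611.29140.

\end{thebibliography}
\end{document}
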